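\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsfonts,amsmath,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{assumption}{Assumption}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\title{Rough diffusions and non-Kingman coalescents as scaling limits of long-range seed banks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We find the large population limit of the genealogy in the Wright-Fisher model with seed bank, in two regimes left open by Blath and coauthors. When the dormancy time has a power law tail of index $\alpha\in(1/2,1)$, allele frequencies converge to a rough Wright-Fisher diffusion with Hurst parameter $\alpha-1/2$. Ancestral lines then merge along the intersections of stable regenerative sets, and this coalescent comes down from infinity. The boundary values $\alpha=1/2$ and $\alpha=1$ are also treated. When a fixed fraction of the seeds stays dormant for $N^\beta$ generations, $N$ being the population size, the limit is Kingman's coalescent if and only if $\beta<1$. It is given by coalescing Brownian motions on a circle for $\beta=1$, and on the line for $\beta>1$. We also obtain a necessary and sufficient condition for a Kingman limit, valid for arbitrary dormancy laws.
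\end{abstract}

\section{Introduction}

A Wright-Fisher model with seed bank is a population with $N$ individuals in each generation $k\in\mathbb Z$. Every individual, independently of the others, draws an age $\eta$ with law $\mu_N$ on $\{1,2,\dots\}$ and picks its parent uniformly in generation $k-\eta$. The age stands for the time spent as a dormant seed or spore. This model is due to Kaj, Krone and Lascoux \cite{KKL}. The basic problem is to find a time scale $T=T_N$ on which the genealogy of a sample has a non-trivial limit as $N$ goes to infinity, and to identify this limit.

When $\mu_N=\mu$ has bounded support, it is shown in \cite{KKL} that the limit is Kingman's coalescent, with $T=N\E[\eta]^2$. This is extended to laws with finite mean in \cite{BGKS}, and further sufficient conditions, based on mixing times, are given in \cite{GPS}. In all these cases, dormancy only slows down the clock. Two families of laws have been proposed in order to capture stronger effects.

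The first one consists of laws with a tail of order $k^{-\alpha}$ and infinite mean \cite{BGKS}, see also \cite{HS} for $N=1$. For $\alpha<1/2$, two ancestral lines may never meet. For $\alpha\in(1/2,1)$, they meet almost surely, after a time with infinite expectation. To our knowledge, no scaling limit has been obtained in this last case.

The second family, introduced in \cite{BEGK}, is
$$\mu_N=(1-\varepsilon)\delta_1+\varepsilon\delta_{\lfloor N^\beta\rfloor}.$$
For small values of $\beta$, Kingman's coalescent is obtained there on the time scale $N^{1+2\beta}$. The other values, and $\beta=1$ in particular, are described as elusive in \cite{BGKW}, because of the lack of Markov property. This led the authors of \cite{BGKW} to a different, Markovian model, whose limit is the seed bank coalescent. Versions of the latter with heavy tails are studied in \cite{GHO,Jiao}. In those works, a line is active for a positive fraction of any bounded time interval in the limit, and frequencies are semi-martingales.

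We determine here the limiting genealogy for both families. Our starting point is that the number of carriers of an allele behaves as a critical Hawkes process with kernel $\mu_N$. Hence we can use the method of Jaisson and Rosenbaum \cite{JR}. They solve the linear feedback by means of the resolvent of the kernel, read the scaling from this resolvent, and pass to the limit in cumulated quantities only. No Markov property is needed. In our setting, the behavior of the resolvent in $L^2$ decides between all the regimes.

For $\alpha\in(1/2,1)$, we get a rough analogue of the Wright-Fisher diffusion together with its genealogy. The answer for the second family is less expected. A transition occurs at $\beta=1$, and from this value on the population behaves as if it were spread over a one-dimensional habitat, although the model contains no space.

Section \ref{assumpt} gives the assumptions and the intuitions. The results are stated and discussed in Section \ref{main} and proved in Section \ref{proofs}. An appendix recalls the published results on which we rely.

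\section{Setting and intuitions for the results}\label{assumpt}

We sample $n$ distinct individuals in generation $0$. The ancestral process $\Pi^N_k$, $k\ge0$, is the partition of $\{1,\dots,n\}$ in which two individuals are in the same block when their ancestral lines have met by generation $-k$.

Forward in time, we consider two types, $0$ and $1$. Fix $y\in(0,1)$, mutation rates $\theta_0,\theta_1\ge0$ and a selection coefficient $\kappa\in\mathbb R$. Set
$$b(x)=\theta_1(1-x)-\theta_0x+\kappa x(1-x).$$
Given a time scale $T=T_N\to\infty$, the frequency of type $1$ is defined by $Y_k=y$ for $k\le0$ and by the following rule for $k\geq 1$. Conditionally on the past, $NY_k$ is binomial with parameters $N$ and
$$p_k=P_k+\frac{b(P_k)}{\sqrt{NT}},\qquad\text{where } P_k=\sum_{j\ge1}\mu_N(j)Y_{k-j}.$$
Note that $p_k\in[0,1]$ for large $N$. When $b=0$, this means that individuals inherit the type of their parent, except that those whose parent lives in a generation $k\le0$ receive independent Bernoulli$(y)$ types. We write $Y^N_t=Y_{\lfloor tT\rfloor}$.

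Let $u_N=\sum_{j\ge0}\mu_N^{*j}$ be the resolvent of $\mu_N$. Thus $u_N(k)=\P[k\in\tau]$, where $\tau$ is a renewal set started at $0$ with step law $\mu_N$. For $k\geq1$, we have
$$Y_k-y=\sum_{j=1}^{k-1}\mu_N(j)(Y_{k-j}-y)+\frac{b(P_k)}{\sqrt{NT}}+(Y_k-p_k).$$
Solving this renewal equation gives
\begin{equation}\label{rep}
Y^N_t=y+\int_{(0,t]}K_N(t-s)\,d(A^N_s+Z^N_s),\qquad K_N(t)=\sqrt{T/N}\,u_N(\lfloor tT\rfloor),
\end{equation}
with
$$A^N_t=\frac1T\sum_{1\le k\le tT}b(P_k),\qquad Z^N_t=\sqrt{N/T}\sum_{1\le k\le tT}(Y_k-p_k).$$
The martingale $Z^N$ is of order one. This suggests the following condition.

\begin{assumption}\label{hK}
There is a subordinator $S$, without killing, whose potential measure $\E\int_0^\infty 1_{\{S_r\in\cdot\}}dr$ has a density $K\in L^2_{loc}(\mathbb R^+)$, and $K_N\to K$ in $L^2_{loc}(\mathbb R^+)$.
\end{assumption}

The square of the resolvent also has a meaning backward in time. Indeed,
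$$H_N(x)=\frac1N\sum_{1\le k\le x}u_N(k)^2$$
is the expected number of individuals shared by two independent lines during $x$ generations. The two families of the introduction are covered by the next assumptions.

\begin{assumption}\label{hP}
The law $\mu_N=\mu$ does not depend on $N$, is aperiodic, and $\bar\mu(k)=\sum_{j>k}\mu(j)$ is regularly varying with index $-\alpha$, where $\alpha\in[1/2,1]$. If $\alpha=1/2$, we also require $\mu(k)=O(\bar\mu(k)/k)$ and $\sum_k u(k)^2=\infty$, where $u=u_N$.
\end{assumption}

\begin{assumption}\label{hA}
We have $\mu_N=(1-\varepsilon)\delta_1+\varepsilon\delta_L$, with $\varepsilon\in(0,1)$ fixed and $L=L_N\to\infty$.
\end{assumption}

Under Assumption \ref{hP}, $u(k)$ is roughly $k^{\alpha-1}$. So for $\alpha>1/2$, we expect $K(t)=t^{\alpha-1}$ and $T$ close to $N^{1/(2\alpha-1)}$.

Under Assumption \ref{hA}, wind the time axis around a circle of length $L+(1-\varepsilon)/\varepsilon$. A line makes about one turn per long jump, and its phase performs a centered random walk. Two lines must meet about $N$ times before they merge. During that period, they explore the circle many times if $L\ll N$, and only a small part of it if $L\gg N$. Thus the phase acts as a space variable as soon as $L$ is at least of order $N$.

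\section{Main results}\label{main}

Convergence of ancestral processes is always meant in law for the Skorohod topology, for every fixed $n$.

\subsection{The limiting coalescents}

Positive times $(\sigma^{ij})_{i<j}$, distinct when finite, define a partition-valued process started from singletons by the following rule:
\begin{quote}
(R) At time $\sigma^{ij}$, the blocks of $i$ and $j$ merge if $i$ and $j$ are both the least elements of their blocks. Otherwise nothing happens.
\end{quote}
Let $(\ell^{ij})_{i<j}$ be continuous non-decreasing processes starting from zero, and let $e^{ij}$ be standard exponential variables, independent of each other and of $\ell$. The \emph{coalescent directed by $\ell$} is given by (R) with
$$\sigma^{ij}=\inf\{t:\ell^{ij}(t)\ge e^{ij}\}.$$
The choice $\ell^{ij}(t)=t$ yields Kingman's coalescent. The construction is consistent in $n$, so it also defines partitions of $\mathbb N$.

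We need the intersection local times of regenerative sets. Such intersections are classical objects, see \cite{Ber}. The following construction suits our purpose.

\begin{proposition}\label{ilt}
Let $S^1,S^2,\dots$ be independent copies of a subordinator with potential density $K\in L^2_{loc}$, and let $\nu^i=\int_0^\infty\delta_{S^i_r}dr$. As $\delta\to0$,
$$\ell^{ij}_\delta(t)=\frac1\delta\int_{[0,t]}\nu^j([x,x+\delta))\,\nu^i(dx)$$
converges in $L^2$. The limit $\ell^{ij}(t)$ has a continuous non-decreasing version and its expectation is $\int_0^tK^2$.
\end{proposition}

We call the coalescent directed by this family the \emph{$S$-coalescent}.

\subsection{The limiting behavior for general dormancy laws}

Our first theorem requires no assumption on $\mu_N$.

\begin{theorem}\label{kingman}
For any sequences $\mu_N$ and $T=T_N\to\infty$, the following statements are equivalent.
\begin{itemize}
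\item[(a)] $(\Pi^N_{\lfloor tT\rfloor})_{t\geq0}$ converges to Kingman's coalescent.
\item[(b)] The coalescence time of two individuals, divided by $T$, converges to a standard exponential variable.
\item[(c)] $H_N(tT)\to t$ for every $t\ge0$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{volterra}
Under Assumption \ref{hK}, $(\Pi^N_{\lfloor tT\rfloor})_{t\geq0}$ converges to the $S$-coalescent. Furthermore, $Y^N$ converges in finite-dimensional distributions, and in law in $L^2_{loc}(\mathbb R^+)$, to a $[0,1]$-valued solution of
\begin{equation}\label{sve}
Y_t=y+\int_0^tK(t-s)b(Y_s)ds+\int_0^tK(t-s)\sqrt{Y_s(1-Y_s)}\,dB_s,
\end{equation}
where $B$ is a Brownian motion. This solution is unique in law.
\end{theorem}

\subsection{Heavy tailed seed banks}

\begin{theorem}\label{power}
Suppose that Assumption \ref{hP} holds.
\begin{itemize}
\item[(i)] If $\alpha\in(1/2,1]$, choose $T$ such that $Tu(T)^2\sim N$. Then Theorem \ref{volterra} applies with $K(t)=t^{\alpha-1}$ and with $S$ the subordinator of Laplace exponent $z^\alpha/\Gamma(\alpha)$. The process $Y$ has a version which is locally H\"older of any order below $\alpha-1/2$. For $\alpha=1$, the limits are Kingman's coalescent and the classical Wright-Fisher diffusion.
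\item[(ii)] If $\alpha=1/2$, set $k_N(t)=\max\{k\in\mathbb N:H_N(k)\le t\}$. Then $(\Pi^N_{k_N(e^t-1)})_{t\geq0}$ converges to Kingman's coalescent.
\end{itemize}
\end{theorem}

For $\alpha\in(1/2,1)$, the limits have the following properties.

\begin{theorem}\label{cdi}
Let $K(t)=t^{\alpha-1}$ with $\alpha\in(1/2,1)$, and let $b=0$. Let $\mathcal N_t$ be the number of blocks of the $S$-coalescent on $\mathbb N$ at time $t$.
\begin{itemize}
\item[(i)] Almost surely, $\mathcal N_t<\infty$ for all $t>0$. As $t\to0$, both $t^{2\alpha-1}\mathcal N_t$ and its inverse are tight.
\item[(ii)] For every $t>0$, $\P[Y_t=0]>0$ and $\P[Y_t=1]>0$. Nevertheless, almost surely, there is no interval of positive length on which $Y$ is identically $0$ or identically $1$.
\end{itemize}
\end{theorem}

\subsection{Seed banks with one long dormancy time}

Let $W^1,W^2,\dots$ be independent Brownian motions starting from zero, with variance $\gamma^2=(1-\varepsilon)/\varepsilon^2$ per unit time. Let $\mathcal L^{ij}_t(x)$ be the continuous density of the occupation measure $\int_0^t\delta_{W^i_s-W^j_s}ds$.

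\begin{theorem}\label{atoms}
Suppose that Assumption \ref{hA} holds.
\begin{itemize}
\item[(i)] If $L/N\to0$ and $T=\varepsilon^2NL^2$, then $(\Pi^N_{\lfloor tT\rfloor})_{t\geq0}$ converges to Kingman's coalescent.
\item[(ii)] If $L/N\to\rho\in(0,\infty]$ and $T=N^2L$, it converges to the coalescent directed by
$$\ell^{ij}(t)=\varepsilon^{-2}\sum_{x\in\rho\mathbb Z}\mathcal L^{ij}_t(x),$$
where $\rho\mathbb Z=\{0\}$ if $\rho=\infty$. The limiting coalescence time of two individuals satisfies, for $z>0$,
\begin{equation}\label{lap}
\E[e^{-z\sigma^{12}}]=\Big(1+2\varepsilon^2\gamma\sqrt z\,\tanh\frac{\rho\sqrt z}{2\gamma}\Big)^{-1}.
\end{equation}
\end{itemize}
In particular, there is a time scale $T$ leading to Kingman's coalescent if and only if $L=o(N)$.
\end{theorem}

\subsection{Discussion}

$\bullet$ For $L=\lfloor N^\beta\rfloor$, the time scale is $N^{1+2\beta}$ when $\beta\le1$ and $N^{2+\beta}$ when $\beta\ge1$. The limits for $\beta\geq1$ are Brownian motions, on a circle or on the line, which merge at a rate given by their local times. They are known as genealogies of one-dimensional stepping stone models, see \cite{DR}.

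$\bullet$ Take $K(t)=t^{\alpha-1}$, $\kappa=0$ and $\theta=\theta_0+\theta_1>0$. Let $f(t)=\lambda t^{\alpha-1}E_{\alpha,\alpha}(-\lambda t^\alpha)$ be the Mittag-Leffler density with $\lambda=\Gamma(\alpha)\theta$. Solving the linear part of \eqref{sve} gives
$$Y_t=y+\Big(\frac{\theta_1}\theta-y\Big)\int_0^tf(s)ds+\frac1\theta\int_0^tf(t-s)\sqrt{Y_s(1-Y_s)}\,dB_s.$$
This is the bounded counterpart of the rough square root process of \cite{JR}, the mutation rate playing the role of the distance to instability. Equations of the form \eqref{sve} with affine drift are constructed in \cite{ACPPS} under the name of Jacobi Volterra processes, and our uniqueness proof follows their moment method. What is new here is their derivation from a population model, and their genealogy.

$\bullet$ The seed bank coalescent of \cite{BGKW} does not come down from infinity. Theorem \ref{cdi} shows that heavy tails lead to the opposite behavior. An allele is absent at a given time with positive probability, but it always comes back.

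$\bullet$ If $\sum u(k)^2<\infty$, two lines merge with probability at most $H_N(\infty)=O(1/N)$, and the genealogy is trivial on every time scale. This is the case for $\alpha\in(0,1/2)$ when $\mu(k)=O(\bar\mu(k)/k)$. If $\mu(k)\sim ck^{-3/2}$, Theorem \ref{power} shows that coalescence times are exponentially large in $N$. The logarithmic clock is similar to that of planar coalescing random walks \cite{CG}.

$\bullet$ We do not claim convergence of $Y^N$ for the Skorohod topology, just as no such claim is made for the intensities in \cite{JR}. Theorem \ref{power} (ii) and Theorem \ref{atoms} only concern the genealogy.

\section{Proofs}\label{proofs}

The letter $C$ stands for a positive constant whose value may change from one occurrence to the next. We often use the following standard fact, see Theorem 3.2 in \cite{Bil}. Suppose that $\xi_{N,\delta}\to\xi_\delta$ in law as $N\to\infty$, that $\xi_\delta\to\xi$ in law as $\delta\to0$, and that $\xi_N-\xi_{N,\delta}\to0$ in probability as $N\to\infty$ and then $\delta\to0$. Then $\xi_N\to\xi$ in law.

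\subsection{Reduction to independent lines}\label{red}

Let $\tau^1,\dots,\tau^n$ be independent copies of $\tau$, and give each point of each set an independent uniform label in $\{1,\dots,N\}$. We say that lines $i$ and $j$ \emph{collide} at $k\ge1$ if $k\in\tau^i\cap\tau^j$ and the two labels agree. Let $\sigma_N^{ij}$ be their first collision time, and set
$$I_N^{ij}(t)=\frac1N\big|\tau^i\cap\tau^j\cap[1,tT]\big|.$$
Together with $0$, the collision times of a pair form a renewal set, which contains $k\ge1$ with probability $u_N(k)^2/N$. This observation goes back to \cite{BGKS,HS}.

Distinct individuals choose their parents independently. Hence we can construct $\Pi^N$ by letting each block follow the line of its least element, and merging the blocks whose lines collide. If $i$ and $j$ are both least elements just before they collide, this is their first collision. So $\Pi^N$ is given by (R) as long as there is no tie among the $\sigma_N^{ij}$. Consequently, convergence of the ancestral process follows from the joint convergence of the rescaled $\sigma_N^{ij}$ to times which are positive, and distinct when finite.

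\begin{lemma}\label{reduc}
Suppose that the finite-dimensional distributions of $(I_N^{ij})_{i<j}$ converge to those of a family $\ell$ of continuous non-decreasing processes. Then $(\Pi^N_{\lfloor tT\rfloor})$ converges to the coalescent directed by $\ell$.
\end{lemma}

\begin{proof}
Fix times $t_{ij}\geq0$. Let $c_k\leq n^2$ be the number of pairs such that $k\in\tau^i\cap\tau^j$ and $k\le t_{ij}T$. The labels of one pair agree with probability $N^{-1}$, and those of two distinct pairs with probability $N^{-2}$. By Bonferroni's inequalities,
\begin{align*}
\P[\sigma_N^{ij}>t_{ij}T\text{ for all }i<j\mid\tau^1,\dots,\tau^n]&=\prod_{k\geq1}\Big(1-\frac{c_k}N+O\big(\frac{c_k}{N^2}\big)\Big)\\
&=\exp\Big(-\big(1+O(N^{-1})\big)\sum_{i<j}I_N^{ij}(t_{ij})\Big).
\end{align*}
The expectation converges to $\E\exp(-\sum\ell^{ij}(t_{ij}))=\P[\sigma^{ij}>t_{ij}\text{ for all }i<j]$. Given $\ell$, the $\sigma^{ij}$ are independent and have no atom in $[0,\infty)$. They are therefore positive, and distinct when finite.
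\end{proof}

\subsection{Proof of Theorem \ref{kingman}}

Clearly (a) implies (b). Let $\varphi_N(z)=\E[e^{-z\sigma_N^{12}/T}]$. The renewal property of the collision times gives
$$\frac1N\sum_{k\ge1}e^{-zk/T}u_N(k)^2=\frac{\varphi_N(z)}{1-\varphi_N(z)}.$$
Under (b), the right-hand side tends to $1/z$ for all $z>0$. Then (c) follows from the continuity theorem for Laplace transforms.

Now assume (c). By monotonicity, the convergence is locally uniform. We have $\E[I_N^{ij}(t)]=H_N(tT)\to t$. Since $\tau^i\cap\tau^j$ is a renewal set with resolvent $u_N^2$,
$$\E[I_N^{ij}(t)^2]=\frac{H_N(tT)}N+\frac2N\sum_{1\le k\le tT}u_N(k)^2H_N(tT-k)\longrightarrow2\int_0^t(t-s)ds=t^2.$$
Hence $I_N^{ij}(t)\to t$ in probability, and Lemma \ref{reduc} yields (a).

\subsection{Proof of Proposition \ref{ilt}}

By the Markov property, the measure $\E[\nu^i(dx)\nu^i(dx')]$ has density
$$q(x,x')=K(x\wedge x')K(|x-x'|),$$
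which is locally square integrable. In particular, $\nu^i$ has no atom. Translations being continuous in $L^2$, the function
$$Q(a,a')=\int_{[0,t]^2}q(x,x')q(x+a,x'+a')dxdx'$$
is continuous. Now $\E[\ell^{ij}_\delta(t)\ell^{ij}_{\delta'}(t)]$ is the average of $Q$ over $[0,\delta]\times[0,\delta']$. It tends to $Q(0,0)$ as $\delta,\delta'\to0$, so $\ell^{ij}_\delta(t)$ is Cauchy in $L^2$. In the same way, $\E[\ell^{ij}(t)]=\int_0^tK^2$ and
$$\E\big[(\ell^{ij}(t)-\ell^{ij}(s))^2\big]=\int_{[s,t]^2}q^2\le2\int_s^tK^2\int_0^{t-s}K^2.$$
Thus the sum of the squared increments along dyadic partitions of a bounded interval tends to zero in $L^1$. Since $\ell^{ij}$ is non-decreasing on the dyadic numbers, it has a continuous version.

\subsection{Proof of the convergence of the genealogy in Theorem \ref{volterra}}

We first consider the cumulated activity of a line, that is the measure
$$\nu_N^i=(NT)^{-1/2}\sum_{k\in\tau^i}\delta_{k/T}.$$
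Renewal functions are subadditive, so $\int_0^tK_N\le C(1+t)$. Therefore the Laplace transform of $K_N$ converges to that of $K$. Writing $\widehat\mu_N$ for the Laplace transform of $\mu_N$, this means that $\sqrt{NT}(1-\widehat\mu_N(z/T))$ converges to the Laplace exponent of $S$. Hence the random walk with step law $\mu_N$, accelerated by $\sqrt{NT}$ and divided by $T$, converges to $S$. Since $S$ is strictly increasing, the inverses converge too: $\nu_N^i([0,\cdot])\to\nu^i([0,\cdot])$ in law, locally uniformly.

Define $I^{ij}_{N,\delta}(t)$ as $\ell^{ij}_\delta(t)$, with $\nu^i_N,\nu^j_N$ in place of $\nu^i,\nu^j$. For fixed $\delta$, these variables converge in law to the $\ell^{ij}_\delta(t)$, jointly for all pairs and finitely many times. By Proposition \ref{ilt} and Lemma \ref{reduc}, it remains to show that
\begin{equation}\label{approx}
\lim_{\delta\to0}\limsup_{N\to\infty}\E\big[(I^{ij}_N(t)-I^{ij}_{N,\delta}(t))^2\big]=0.
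\end{equation}
Let $R_d=N^{-1}|\{0\le k\le tT:k\in\tau^i,\ k+d\in\tau^j\}|$. Then
$$I_N^{ij}(t)=R_0-\frac1N,\qquad I^{ij}_{N,\delta}(t)=\frac1{\delta T}\sum_{0\le d<\delta T}R_d.$$
Set $q_N(x,x')=(T/N)\P[\lfloor xT\rfloor\in\tau,\lfloor x'T\rfloor\in\tau]$ and $t_N=(\lfloor tT\rfloor+1)/T$. We have
$$\E[R_dR_{d'}]=\int_{[0,t_N]^2}q_N(x,x')\,q_N(x+d/T,x'+d'/T)\,dxdx'.$$
At each point, $q_N(x,x')$ equals $K_N(x\wedge x')$ times either $K_N(|x-x'|)$ or $K_N(|x-x'|+1/T)$. Both products converge to $q$ in $L^2_{loc}$, hence so does $q_N$. Therefore $\E[R_dR_{d'}]=Q(d/T,d'/T)+o(1)$, uniformly in $d,d'\le T$. Expanding the square and using the continuity of $Q$ at the origin, we obtain \eqref{approx}.

\subsection{Proof of the convergence of the frequencies in Theorem \ref{volterra}}

As in \cite{JR}, we only prove tightness for cumulated processes. The angle bracket of $Z^N$ is
$$V^N_t=\frac1T\sum_{1\le k\le tT}p_k(1-p_k).$$
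The increments of $A^N$ and $V^N$ over $[s,t]$ are bounded by $C(t-s+1/T)$. Moreover, $\E[(Y_k-p_k)^4]\le C/N^2$, so that $\E\sum_{s\le t}|\Delta Z^N_s|^4\le Ct/T$. By Theorem VI-4.13 in \cite{JS}, the sequence $(A^N,Z^N,V^N)$ is tight, and its limit points are continuous. By Rosenthal's inequality, $Z^N_t$ is bounded in $L^4$. So for any limit point $(A,Z,V)$, the process $Z$ is a martingale with bracket $V$ in the filtration of the triple, and $A$ and $V$ are Lipschitz.

We work along a converging subsequence and on an interval $[0,t_0]$. Let $X^N=A^N+Z^N$, $X=A+Z$ and
$$Y_t=y+\int_0^tK(t-s)dX_s.$$
This process is adapted and continuous in $L^2$, so we can take it progressively measurable. For $g$ of class $C^1$,
$$\int_{(0,t]}g(t-s)dX^N_s=g(0)X^N_t+\int_0^tg'(t-s)X^N_sds$$
is a continuous function of $X^N$ for the uniform topology. The bounds on $A^N$ and $V^N$ give
$$\limsup_{N\to\infty}\sup_{t\le t_0}\E\Big[\Big(\int_{(0,t]}(K_N-g)(t-s)dX^N_s\Big)^2\Big]\le C\|K-g\|^2_{L^2[0,t_0]},$$
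and the same bound holds with $K$ and $X$ in place of $K_N$ and $X^N$. We let $g$ tend to $K$ and use \eqref{rep}. This shows that $Y^N\to Y$, jointly with the triple, in finite-dimensional distributions and in law in $L^2[0,t_0]$.

Since $\E[(Y_k-p_k)^2]+\E[(Y_k-P_k)^2]\le C/N$, we deduce that
$$A_t=\int_0^tb(Y_s)ds,\qquad V_t=\int_0^tY_s(1-Y_s)ds.$$
On an extension of the space, we then have $dZ=\sqrt{Y(1-Y)}dB$. This is \eqref{sve}.

We turn to uniqueness, first for $\kappa=0$. Let $Y$ be a $[0,1]$-valued solution and let $dX=b(Y)dt+\sqrt{Y(1-Y)}dB$, $X_0=0$. Put $K=0$ on $(-\infty,0]$ and
$$G_t(r)=y+\int_0^tK(r-s)dX_s,\qquad\Phi_t(r_1,\dots,r_n)=\E\Big[\prod_{i=1}^nG_t(r_i)\Big].$$
Note that $G_t(r)=Y_r$ for $t\ge r$. By the Burkholder-Davis-Gundy inequality, $\Phi$ is bounded for fixed $n$ and $t,r_i\le t_0$. Write $r^i$ and $r^{ij}$ for the vector $r$ with the indicated coordinates removed. It\^o's formula gives
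\begin{align*}
\Phi_t(r)=y^n&+\sum_i\int_0^tK(r_i-s)\big(\theta_1\Phi_s(r^i)-(\theta_0+\theta_1)\Phi_s(s,r^i)\big)ds\\
&+\sum_{i<j}\int_0^tK(r_i-s)K(r_j-s)\big(\Phi_s(s,r^{ij})-\Phi_s(s,s,r^{ij})\big)ds.
\end{align*}
Consider two solutions whose functions $\Phi$ agree for fewer than $n$ arguments. Let $D_t$ be the supremum over $r\in[0,t_0]^n$ of the absolute difference for $n$ arguments. If $D=0$ on $[0,a]$, then
$$\sup_{t\le (a+\delta)\wedge t_0}D_t\le C\Big(\sup_{x\le t_0}\int_{x-\delta}^x(K+K^2)\Big)\sup_{t\le (a+\delta)\wedge t_0}D_t.$$
For $\delta$ small, independently of $a$, this forces $D=0$ up to time $a+\delta$. By induction on $a$ and $n$, all joint moments of $Y$ are determined. Since $Y$ is bounded, so is its law.

For general $\kappa$, Girsanov's theorem provides an equivalent measure $\mathbb Q$ under which $Y$ solves the equation with $\kappa=0$ on $[0,t_0]$, and
$$\frac{d\P}{d\mathbb Q}=\exp\Big(\kappa X_{t_0}-\kappa\int_0^{t_0}\big(\theta_1(1-Y_s)-\theta_0Y_s\big)ds-\frac{\kappa^2}2\int_0^{t_0}Y_s(1-Y_s)ds\Big).$$
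The stochastic Fubini theorem gives $K*X(t)=\int_0^t(Y_s-y)ds$. A potential measure charges every neighborhood of zero, so convolution with $K$ is injective by Titchmarsh's theorem. Thus $X$, and hence the density, is a fixed measurable function of $Y$. Uniqueness follows, and with it the convergence of the whole sequence.

\subsection{Proof of Theorem \ref{power}}

By Proposition \ref{srt}, $u$ is regularly varying with index $\alpha-1$.

Let $\alpha>1/2$. Then $K_N(t)\to t^{\alpha-1}$ for $t>0$, and Karamata's theorem gives $\int_0^tK_N^2\to t^{2\alpha-1}/(2\alpha-1)$. Pointwise convergence and convergence of the norms imply convergence in $L^2_{loc}$. The Laplace transform of $t^{\alpha-1}$ is $\Gamma(\alpha)z^{-\alpha}$, so Assumption \ref{hK} holds with the stated subordinator. Next, let $X$ be a continuous semi-martingale whose drift and bracket have bounded densities. The Burkholder-Davis-Gundy inequality gives, for $p\geq2$ and $t,t'\le t_0$,
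\begin{equation}\label{bdg}
\Big\|\int_0^tK(t-s)dX_s-\int_0^{t'}K(t'-s)dX_s\Big\|_{L^p}\le C_p|t-t'|^{\alpha-1/2}.
\end{equation}
Kolmogorov's criterion ends the proof of (i).

Let now $\alpha=1/2$. By Section \ref{red}, it suffices to show that for positive rational numbers $t_{ij}$,
\begin{equation}\label{half}
\P[\sigma_N^{ij}>k_N(t_{ij})\text{ for all }i<j]\to\prod_{i<j}\frac1{1+t_{ij}}.
\end{equation}
Indeed, the variables $\log(1+H_N(\sigma_N^{ij}))$ then converge to independent standard exponential variables.

The function $H=NH_N$ is slowly varying and $ku(k)^2=o(H(k))$, see Proposition 1.5.9a in \cite{BGT}. Fix $t,\delta>0$ and set $a=k_N(t)$, $a'=k_N(t+\delta)$. Then $H_N(Ma)\to t$ for every $M>0$, $H_N(2a')\to t+\delta$, and $ku(k)^2=o(N)$ uniformly in $k\in[a,a']$.

\emph{One pair.} Let $x_i$ be the first point of $\tau^i$ after $a$. Let $\mathcal G$ be the $\sigma$-algebra generated by the $x_i$ and by the labeled lines up to $a$. By Proposition \ref{srt}, the event
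$$\{x_i\vee x_j\le Ma,\ |x_i-x_j|\ge a/M\}$$
has probability close to one for $M$ and $N$ large. On this event, for fixed $M'>2M$,
$$\sum_{x_i\vee x_j\le k\le M'a}u(k-x_i)u(k-x_j)=O(au(a)^2)=o(N),$$
because one factor is $O(u(a))$ and the other sums to $O(au(a))$. For $k>M'a$, the summand is $u(k)^2(1+O(M/M')+o(1))$. Hence, given $\mathcal G$, the expected numbers of collisions of the pair in $(a,a']$ and in $(a,2a']$ both tend to $\delta$ in probability.

Suppose that the pair collides in $(a,a']$, first at time $k$. The interval $[k,k+a']$ contains all its collisions in $(a,a']$ and is included in $(a,2a']$. By the renewal property, the expected number of collisions in this interval is $1+H_N(a')$. Therefore, in probability,
\begin{equation}\label{one}
\P[i\text{ and }j\text{ collide in }(a,a']\mid\mathcal G]\to\frac\delta{1+t+\delta}.
\end{equation}

\emph{Two pairs.} Two disjoint pairs both collide in $(a,a']$ with probability at most $\delta^2+o(1)$. If the pairs share a line, the expected product of their numbers of collisions is at most
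$$\frac2{N^2}\sum_{a<k\le a'}u(k)^2\sum_{k\le k'\le a'}u(k'-k)u(k').$$
In the inner sum, the terms $k'\le2k$ contribute $O(ku(k)^2)=o(N)$, and each other term is at most $Cu(k')^2$. So the whole expression is at most $C\delta^2+o(1)$.

Now take $\delta$ such that all the $t_{ij}$ are multiples of $\delta$. Let $n_l$ be the number of pairs with $t_{ij}>l\delta$. A collision occurs by time $k_N(\delta)$ with probability at most $C\delta$. On the next intervals $(k_N(l\delta),k_N((l+1)\delta)]$, we condition successively and apply Bonferroni's inequalities, with \eqref{one} and the bound for two pairs. The left-hand side of \eqref{half} is then
$$\prod_{l\ge1}\Big(1-\frac{n_l\delta}{1+(l+1)\delta}\Big)+O(\delta)+o(1).$$
Letting $\delta\to0$ gives \eqref{half}.

\subsection{Proof of Theorem \ref{cdi}}

We start with a duality relation. In the model with $b=0$, the probability that $n$ given individuals of generation $k$ are all of type $0$ is $\E[(1-P_k)^n]$. Following their lines backward, it also equals $\E[(1-y)^{|\Pi^N_{k-1}|}]$, where $|\cdot|$ is the number of blocks. We take $k=\lfloor tT\rfloor$, use Theorem \ref{power}, and then let $n\to\infty$. This gives
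\begin{equation}\label{dual}
\P[Y_t=0]=\E[(1-y)^{\mathcal N_t}]\quad\text{and likewise}\quad\P[Y_t=1]=\E[y^{\mathcal N_t}].
\end{equation}

We bound $\P[Y_t=0]$ from below by means of a Riccati-Volterra equation. This equation is used in \cite{BJ,FGW} to show that the rough square root process has an atom at zero. A related combination of duality and comparison with a branching model appears in \cite{BMS}.

For $\lambda>0$, Proposition \ref{ric} gives a non-negative $\psi\in L^2_{loc}$ such that $\psi=\lambda K-\frac14K*\psi^2$. Let
$$\Psi(t)=\lambda-\frac14\int_0^t\psi^2,\qquad\widetilde K(t)=\frac{t^{-\alpha}}{\Gamma(\alpha)\Gamma(1-\alpha)}.$$
Note that $\widetilde K*K=1$.

\begin{lemma}\label{Psi}
For $t\le1$, we have $\Psi(t)\le Ct^{1-2\alpha}$, where $C$ does not depend on $\lambda$.
\end{lemma}

\begin{proof}
Convolving the equation with $\widetilde K$ gives $\Psi=\widetilde K*\psi$ almost everywhere. So $\Psi$ is non-negative and non-increasing. Let $M=\sup_{s\le1}s^{2\alpha-1}\Psi(s)$, which is finite. For $s\le1/2$, the Cauchy-Schwarz inequality yields
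$$\int_s^{2s}\psi\le\sqrt{4s\Psi(s)}\le2\sqrt M\,s^{1-\alpha}.$$
Summing over dyadic intervals, $\int_0^t\psi\le C\sqrt M\,t^{1-\alpha}$. Thus
$$t\Psi(t)\le\int_0^t\widetilde K*\psi\le Ct^{1-\alpha}\int_0^t\psi\le C\sqrt M\,t^{2-2\alpha},$$
and so $M\le C\sqrt M$.
\end{proof}

Let $y\le1/4$, $t\le1$ and $dZ=\sqrt{Y(1-Y)}dB$. The equation for $\psi$ and the stochastic Fubini theorem give
$$\lambda Y_t=y\Psi(t)+\int_0^t\psi(t-s)dZ_s+\frac14\int_0^t\psi(t-s)^2Y_sds.$$
By Novikov's criterion, we can define a probability measure $\mathbb Q$ by
$$\frac{d\mathbb Q}{d\P}=\exp\Big(-\int_0^t\psi(t-s)dZ_s-\frac12\int_0^t\psi(t-s)^2Y_s(1-Y_s)ds\Big).$$
Then
$$\E[e^{-\lambda Y_t}]=e^{-y\Psi(t)}\,\E_{\mathbb Q}\Big[\exp\Big(\frac14\int_0^t\psi(t-s)^2Y_s(1-2Y_s)ds\Big)\Big]\ge e^{-y\Psi(t)}\,\mathbb Q\big[\sup_{s\le t}Y_s\le1/2\big].$$
Under $\mathbb Q$, $Z$ is a martingale $\widetilde Z$ plus a non-increasing process. Hence $Y_s\le y+\int_0^sK(s-r)d\widetilde Z_r$. By \eqref{bdg} and Kolmogorov's chaining, the supremum over $[0,t]$ of this integral has expectation at most $Ct^{\alpha-1/2}$. We use Markov's inequality and Lemma \ref{Psi}, and let $\lambda\to\infty$. In view of \eqref{dual}, we obtain
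\begin{equation}\label{low}
\E[(1-y)^{\mathcal N_t}]\ge1-Cyt^{1-2\alpha}-Ct^{\alpha-1/2}.
\end{equation}

Letting $y\to0$ gives $\P[\mathcal N_t<\infty]\ge1-Ct^{\alpha-1/2}$. Since $\mathcal N_t$ is non-increasing, it is almost surely finite for all $t>0$. Taking $y=t^{2\alpha-1}/x$ in \eqref{low}, with $x\geq 4$, we get
$$(1-e^{-1})\,\P[t^{2\alpha-1}\mathcal N_t\ge x]\le C/x+Ct^{\alpha-1/2}.$$
In the other direction, if $\mathcal N_t\le r$, then at least $n^2/r$ ordered pairs of $\{1,\dots,n\}$ lie in a common block. The partition is exchangeable, being the limit of exchangeable partitions. So Markov's inequality and the limit $n\to\infty$ give
$$\P[\mathcal N_t\le r]\le r\,\P[\sigma^{12}\le t]\le r\,\E[\ell^{12}(t)]=\frac{r\,t^{2\alpha-1}}{2\alpha-1}.$$
This proves (i). The first claim of (ii) follows from \eqref{dual}.

Finally, convolving \eqref{sve} with $\widetilde K$ shows that almost surely $Z=\widetilde K*(Y-y)$. Suppose that $Y=0$ on $[a,a']$. Then $Z$ is constant on this interval, since its bracket is. But for $s\in(a,a')$,
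$$Z_s=\int_0^a\widetilde K(s-r)Y_rdr-y\int_0^s\widetilde K(r)dr$$
is strictly decreasing, a contradiction. The same argument applies to $1-Y$.

\subsection{Proof of Theorem \ref{atoms}}

Let $G_1,G_2,\dots$ be the numbers of unit steps of a line before each of its long jumps. They are independent, with $\P[G_j=g]=\varepsilon(1-\varepsilon)^g$ for $g\ge0$, mean $m=(1-\varepsilon)/\varepsilon$ and variance $\gamma^2$. Set $\Lambda=L+m$ and $V_j=jL+G_1+\dots+G_j$. The set $\tau$ is the disjoint union of the integer intervals
$$\mathcal C_j=[V_j,V_j+G_{j+1}],\qquad j\ge0.$$

\subsubsection*{The case $L/N\to0$}

We check (c) in Theorem \ref{kingman}. Let $v(k)=\sum_{j\ge0}\P[V_j=k]\le1$. Since $\P[G_1\ge g]=\varepsilon^{-1}\P[G_1=g]$ for $g\geq0$, we have $u_N(k)=\varepsilon^{-1}v(k+L)$. Therefore
\begin{equation}\label{sumv}
1+NH_N(tT)=\varepsilon^{-2}\sum_{j\ge1}\E\big[v(V_j)1_{\{V_j\le tT+L\}}\big].
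\end{equation}

\begin{lemma}\label{flat}
For $j\ge1$, we have $|\E[v(V_j)]-1/\Lambda|\le C/\sqrt j$, uniformly in $L$.
\end{lemma}

\begin{proof}
Let $f(x)=\P[V_j=x]$. This shifted negative binomial law is unimodal, with maximum at most $C/\sqrt j$. Hence $\sum_x|f(x+1)-f(x)|\le C/\sqrt j$. By independence of the increments,
$$\Lambda\,\E[v(V_j)]=\Lambda\sum_{i\ge0}\E[f(V_i)]=\E\sum_{i\ge0}(V_{i+1}-V_i)f(V_i).$$
The last sum differs from $\sum_xf(x)=1$ by at most
$$\sum_{x\geq0}|f(x+1)-f(x)|\,(x^+-x),$$
where $x^+$ is the first $V_i$ larger than $x$. The lack of memory of the geometric law gives $\E[x^+-x]\le\Lambda$, which ends the proof.
\end{proof}

Let $J=tT/L=t\varepsilon^2NL$ and $\delta>0$. In \eqref{sumv}, the terms $j>J+1$ vanish. For $j\le(1-\delta)J$, the indicator is one unless $G_1+\dots+G_j>\delta JL$. For $L$ large, this event has probability at most $e^{-J}$. By Lemma \ref{flat}, the sum in \eqref{sumv} lies between $(1-\delta)J/\Lambda-C\sqrt J$ and $J/\Lambda+C\sqrt J$. Now $J/\Lambda\sim t\varepsilon^2N$, and $\sqrt J=o(N)$ because $L=o(N)$. Hence $H_N(tT)\to t$.

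\subsubsection*{The case $L/N\to\rho>0$}

We apply Lemma \ref{reduc}. By Donsker's theorem, the processes
$$W^i_N(t)=\big(V^i_{\lfloor tN^2\rfloor}-\Lambda\lfloor tN^2\rfloor\big)/N$$
converge jointly to the $W^i$. We approximate $I_N^{12}(t)$ in probability by functionals of these processes. The convergence will then hold jointly for all pairs and finitely many times. For $d\ge0$, let
$$J_d(t)=\frac1N\sum_{0\le j\le tN^2}|\mathcal C^1_j\cap\mathcal C^2_{j+d}|,$$
and define $J_{-d}$ by exchanging the two lines.

Fix $M$ and consider the event where $|W^1_N|$ and $|W^2_N|$ stay below $M$ on $[0,t+2]$. On this event, $\mathcal C^i_j\subset j\Lambda+[-MN,MN+m]$ for $j\le(t+1)N^2$. So for any small $\delta>0$ and $N$ large,
\begin{equation}\label{sand}
\sum_{|d|\le3M/\rho}J_d(t-\delta)-\frac1N\le I^{12}_N(t)\le\sum_{|d|\le3M/\rho}J_d(t+\delta).
\end{equation}
The event has probability close to one for $M$ large, and local times are continuous in $t$. It is therefore enough to prove that
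\begin{equation}\label{Jd}
J_d(t)\to\varepsilon^{-2}\mathcal L^{12}_t(d\rho),
\end{equation}
jointly with the $W_N^i$, for fixed $d\ge0$. If $\rho=\infty$, only $d=0$ is needed and $d\rho$ is read as $0$.

The sequence $D_j=V^1_j-V^2_{j+d}$ is a random walk with independent starting point, and $D_{\lfloor sN^2\rfloor}/N\to W^1_s-W^2_s-d\rho$. Its steps are symmetric and aperiodic, have finite variance, and their law does not depend on $N$. By Fourier inversion, its transition probabilities satisfy
\begin{equation}\label{llt}
\pi_l(x)\le C/\sqrt l,\qquad|\pi_l(x+1)-\pi_l(x)|\le C/l,\qquad l\geq1.
\end{equation}
In particular, $\sum_{j\le tN^2}\E|g(D_j)|\le CN\sum_x|g(x)|$ for any function $g$.

We have
$$|\mathcal C^1_j\cap\mathcal C^2_{j+d}|=\big|[D_j,D_j+G^1_{j+1}]\cap[0,G^2_{j+d+1}]\big|.$$
Given $G^1_1,\dots,G^1_j$ and $G^2_1,\dots,G^2_{j+d}$, this variable has mean $f(D_j)$ and second moment $f_2(D_j)$. Here $f$ and $f_2$ decay exponentially and
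$$\sum_xf(x)=\E[G_1+1]^2=\varepsilon^{-2}.$$
Thus $NJ_d(t)-\sum_{j\le tN^2}f(D_j)$ is a sum of martingale differences, with variance $O(N)$.

Next, let $h=\lceil\delta N\rceil$ and $g=f-\varepsilon^{-2}h^{-1}1_{[0,h)}$. Then $\sum g(x)=0$, $\sum|g(x)|\le C$ and $\sum|xg(x)|\le Ch$. By \eqref{llt}, uniformly in $x'$,
$$\Big|\sum_xg(x)\pi_l(x-x')\Big|\le C\min(l^{-1/2},h/l)\le C\sqrt h\,l^{-3/4}.$$
Expanding the square and using the Markov property, we get
$$\E\Big[\Big(\frac1N\sum_{j\le tN^2}g(D_j)\Big)^2\Big]\le\frac CN\Big(1+\sqrt h\sum_{1\le l\le tN^2}l^{-3/4}\Big)\le C\sqrt\delta+o(1).$$
Finally, for fixed $\delta$,
$$\frac1{Nh}\sum_{j\le tN^2}1_{\{0\le D_j<h\}}\to\frac1\delta\int_0^t1_{\{0\le W^1_s-W^2_s-d\rho<\delta\}}ds$$
in law, jointly with the $W^i_N$. The right-hand side tends to $\mathcal L^{12}_t(d\rho)$ as $\delta\to0$. This proves \eqref{Jd}, and the convergence of the genealogy follows from \eqref{sand}.

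It remains to establish \eqref{lap}. The resolvent density of $W^1-W^2$ is $e^{-|x|\sqrt z/\gamma}/(2\gamma\sqrt z)$. Summing over $x\in\rho\mathbb Z$,
$$\E\int_0^\infty e^{-zt}d\ell^{12}(t)=\frac1{2\varepsilon^2\gamma\sqrt z}\coth\frac{\rho\sqrt z}{2\gamma}.$$
The process $\ell^{12}$ is a local time at zero of $W^1-W^2$ modulo $\rho$. So its inverse is a subordinator, whose Laplace exponent is the reciprocal of this quantity. Evaluating it at the exponential time $e^{12}$ gives \eqref{lap}.

The law \eqref{lap} is carried by $(0,\infty)$ and is not exponential. If $L/N$ does not tend to zero, it is the limit along a subsequence. By convergence of types, no time scale can then lead to Kingman's coalescent.

\appendix
\section{Technical appendix}

\subsection{Renewal sequences}

The first statement below is the strong renewal theorem. It is due to \cite{GL} for $\alpha\in(1/2,1)$, to \cite{Don} for $\alpha\le1/2$, and to \cite{Eri} for $\alpha=1$ with infinite mean. With finite mean, it is the classical renewal theorem. The second statement is the Dynkin-Lamperti theorem, see Section 8.6 in \cite{BGT}.

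\begin{proposition}\label{srt}
Let $\mu$ be aperiodic, with $\bar\mu$ regularly varying of index $-\alpha$, $\alpha\in(0,1]$. If $\alpha\le1/2$, assume that $\mu(k)=O(\bar\mu(k)/k)$. Then
$$u(k)\sim\frac{\sin(\pi\alpha)}{\pi k\bar\mu(k)}\ \text{ if }\alpha<1,\qquad u(k)\sim\Big(\sum_{j=0}^k\bar\mu(j)\Big)^{-1}\ \text{ if }\alpha=1.$$
Moreover, if $\alpha<1$, the first point of $\tau$ after $a$, divided by $a$, converges in law as $a\to\infty$ to a variable with a density on $(1,\infty)$.
\end{proposition}

\subsection{The Riccati-Volterra equation}

Up to a change of sign, the next result is a special case of Theorem 6.1 in \cite{ALP}.

\begin{proposition}\label{ric}
Let $K(t)=t^{\alpha-1}$ with $\alpha\in(1/2,1)$, and let $\lambda,c>0$. The equation $\psi=\lambda K-cK*\psi^2$ has a unique solution in $L^2_{loc}(\mathbb R^+)$, and this solution is non-negative.
\end{proposition}

\begin{thebibliography}{99}

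\bibitem{ACPPS} E.~Abi~Jaber, C.~Cuchiero, L.~Pelizzari, S.~Pulido, and S.~Svaluto-Ferro. Polynomial Volterra processes. {\em Electronic Journal of Probability}, 29, 2024.

\bibitem{ALP} E.~Abi~Jaber, M.~Larsson, and S.~Pulido. Affine Volterra processes. {\em The Annals of Applied Probability}, 29, 2019.

\bibitem{BMS} C.~Barnes, L.~Mytnik, and Z.~Sun. On the coming down from infinity of coalescing Brownian motions. {\em The Annals of Probability}, 52, 2024.

\bibitem{Ber} J.~Bertoin. Intersection of independent regenerative sets. {\em Probability Theory and Related Fields}, 114, 1999.

\bibitem{Bil} P.~Billingsley. {\em Convergence of probability measures}. Wiley, second edition, 1999.

\bibitem{BGT} N.~H. Bingham, C.~M. Goldie, and J.~L. Teugels. {\em Regular variation}. Cambridge University Press, 1989.

\bibitem{BEGK} J.~Blath, B.~Eldon, A.~Gonz\'alez~Casanova, and N.~Kurt. Genealogy of a Wright-Fisher model with strong seed bank component. arXiv:1403.2925, 2014.

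\bibitem{BGKS} J.~Blath, A.~Gonz\'alez~Casanova, N.~Kurt, and D.~Span\`o. The ancestral process of long-range seed bank models. {\em Journal of Applied Probability}, 50, 2013.

\bibitem{BGKW} J.~Blath, A.~Gonz\'alez~Casanova, N.~Kurt, and M.~Wilke-Berenguer. A new coalescent for seed-bank models. {\em The Annals of Applied Probability}, 26, 2016.

\bibitem{BJ} Bourdon and Jeannin. Moments and boundary attainment in Volterra volatility models: Bergomi and rough Heston. arXiv:2606.07482, 2026.

\bibitem{CG} J.~T. Cox and D.~Griffeath. Diffusive clustering in the two dimensional voter model. {\em The Annals of Probability}, 14, 1986.

\bibitem{Don} R.~A. Doney. One-sided local large deviation and renewal theorems in the case of infinite mean. {\em Probability Theory and Related Fields}, 107, 1997.

\bibitem{DR} R.~Durrett and M.~Restrepo. One-dimensional stepping stone models, sardine genetics and Brownian local time. {\em The Annals of Applied Probability}, 18, 2008.

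\bibitem{Eri} K.~B. Erickson. Strong renewal theorems with infinite mean. {\em Transactions of the American Mathematical Society}, 151, 1970.

\bibitem{FGW} M.~Friesen, S.~Gerhold, and K.~Wiedermann. Boundary behaviour of the Volterra square-root process. arXiv:2606.07290, 2026.

\bibitem{GL} A.~Garsia and J.~Lamperti. A discrete renewal theorem with infinite mean. {\em Commentarii Mathematici Helvetici}, 37, 1962.

\bibitem{GPS} A.~Gonz\'alez~Casanova, L.~Pe\~naloza, and A.~Siri-J\'egousse. Seed bank Cannings graphs: how dormancy smoothes random genetic drift. {\em ALEA}, 20, 2023.

\bibitem{GHO} A.~Greven, F.~den Hollander, and M.~Oomen. Spatial populations with seed-bank: well-posedness, duality and equilibrium. {\em Electronic Journal of Probability}, 27, 2022.

\bibitem{HS} A.~Hammond and S.~Sheffield. Power law P\'olya's urn and fractional Brownian motion. {\em Probability Theory and Related Fields}, 157, 2013.

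\bibitem{JS} J.~Jacod and A.~N. Shiryaev. {\em Limit theorems for stochastic processes}. Springer, 2003.

\bibitem{JR} T.~Jaisson and M.~Rosenbaum. Rough fractional diffusions as scaling limits of nearly unstable heavy tailed Hawkes processes. {\em The Annals of Applied Probability}, 26, 2016.

\bibitem{Jiao} L.~Jiao. Wright-Fisher diffusion and coalescent with a continuum of seed-banks. arXiv:2307.07110, 2023.

\bibitem{KKL} I.~Kaj, S.~M. Krone, and M.~Lascoux. Coalescent theory for seed bank models. {\em Journal of Applied Probability}, 38, 2001.

\end{thebibliography}

\end{document}
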